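\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\loc}[1]{[\![#1]\!]}
\allowdisplaybreaks

\begin{document}

\title[Exponential Phan-Thien--Tanner flows]{Global well-posedness of exponential Phan-Thien--Tanner flows with large data and no stress diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the exponential Phan-Thien--Tanner model of polymer melts, with solvent viscosity and without stress diffusion, in a bounded domain with no-slip walls or on the torus. We first show that a strong solution can be continued as long as the velocity stays in a Serrin class. No condition on the elastic stress is needed.

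We then prove that strong solutions are global for arbitrarily large data, forces and Weissenberg numbers. This holds in two dimensions at every Reynolds number, and in three dimensions when the Reynolds number is zero or lies below a threshold determined by the size of the data. To our knowledge, this is the first large-data global regularity theorem in more than one dimension for a standard differential viscoelastic model with neither stress diffusion nor a built-in bound on the stress. The proof combines an effective viscous flux adapted to the boundary with a separation of the conformation tensor into size and shape.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the incompressible Phan-Thien--Tanner (PTT) system \cite{PT77,P78}:
\begin{equation}\label{sys}
\begin{cases}
\ \rho(u_t+u\cdot\na u)-\mu\Delta u+\na P=\kappa\diver\bA+g,\\
\ \bA_t+u\cdot\na\bA=\bL\bA+\bA\bL^\top-f(\tr\bA)(\bA-\bI),\\
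\ \diver u=0
\end{cases}
\end{equation}
in $\Omega\times\mathbb R^+$. Here $n=2,3$, and $\Omega$ is a bounded smooth domain of $\mathbb R^n$ or the torus $\mathbb T^n$. The unknowns are the velocity $u$, the pressure $P$, and the conformation tensor $\bA$, a symmetric positive definite matrix. The force $g$ is given, and
\[
\bL=\na u-(1-a)D(u),\qquad D(u)=\tfrac12\big(\na u+(\na u)^\top\big),\qquad 0<a\le1.
\]
The value $a=1$ gives the upper convected derivative. The solvent viscosity $\mu$ and the elastic modulus $\kappa$ are positive constants. The constant $\rho\ge0$ is the Reynolds number, and $\rho=0$ describes creeping flow. We impose
\begin{equation}\label{data}
(\rho u,\bA)|_{t=0}=(\rho u_0,\bA_0),\qquad u|_{\pa\Omega}=0.
\end{equation}
On the torus there is no boundary condition, and velocities and forces have mean zero.

The exponential model \cite{P78} is given by the relaxation rate
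\begin{equation}\label{exp}
f(\sigma)=\lambda^{-1}\exp\big(\varepsilon(\sigma-n)/a\big),\qquad \lambda,\varepsilon>0,
\end{equation}
where $\lambda$ is the Weissenberg number. Indeed, with $\tau=\kappa(\bA-\bI)$ and $\eta_p=a\kappa\lambda$, the second equation of \eqref{sys} takes its usual form
\[
\lambda\big(\tau_t+u\cdot\na\tau-\bL\tau-\tau\bL^\top\big)+\exp\Big(\frac{\varepsilon\lambda}{\eta_p}\tr\tau\Big)\tau=2\eta_pD(u).
\]
An affine $f$ gives the linear PTT model, and a constant $f$ with $a=1$ gives the Oldroyd-B model.

Differential models of this kind have been studied extensively. Local strong solutions and global small solutions go back to Guillop\'e and Saut \cite{GS90}; see \cite{FGO98} for an $L^p$ theory. Chen, Luo and Yao \cite{CLY19} treated a linear PTT law, for which they obtained global small solutions, and also blow-up for initial stresses of negative trace. For large data, Lions and Masmoudi \cite{LM00} constructed global weak solutions of the corotational model. Weak solutions of the FENE-P, Giesekus and PTT models were studied by Masmoudi \cite{M11}; see also \cite{BLLM22}. These constructions give neither uniqueness nor regularity.

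Whether large strong solutions exist for all time is a long-standing question for the standard differential models, even in two dimensions and even for creeping flow; see \cite{R00,RT21} for background. The positive answers known to us require one of the following features.
\begin{itemize}
\item A diffusion term is added to the stress equation: Constantin--Kliegl \cite{CK12}, Elgindi--Rousset \cite{ER15}, and recently Wang--Zhang--Zhang \cite{WZZ26} for planar creeping flow in a bounded domain.
\item The stress is bounded by construction: Constantin--Masmoudi \cite{CM08} for kinetic models on compact manifolds, and Chupin \cite{C14} for certain integral laws.
\item The flow rotates the molecules without stretching them: Lin--Zhang--Zhang \cite{LZZ08}.
\item The model is changed so that the spring potential responds to the rate of strain: Constantin--Sun \cite{CS12}.
\item The motion is a parallel shear flow: Renardy \cite{R09}.
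\end{itemize}
In the absence of such features, the available results are conditional. For the Oldroyd-B model, a bound on the stress prevents blow-up in two dimensions (Chemin--Masmoudi \cite{ChM01}) and in three-dimensional creeping flow (Kupferman--Mangoubi--Titi \cite{KMT08}). For Hookean viscoelasticity, Feng, Zhu and Zi \cite{FZZ17} on the torus, and Wang, Xin, Yang and Yuan \cite{WXYY26} in the whole space, showed that a bound on the deformation gradient suffices, together with a Serrin condition if $n=3$. In \cite{WXYY26} this bound is then obtained for data near equilibrium by means of effective viscous fluxes.

Here we use the flux method of \cite{WXYY26} to answer the large-data question for the unmodified exponential PTT model. More generally, we allow any $f\in C^\infty([0,\infty))$ such that
\begin{equation}\label{H}
f>0,\qquad f'>0,\qquad \lim_{\sigma\to\infty}\frac{f(\sigma)}{\sigma^k}=\infty\ \text{ for every }k,\qquad \int_1^\infty\frac{\log f(\sigma)}{\sigma^2}\,d\sigma=\infty.
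\end{equation}
The law \eqref{exp} satisfies \eqref{H} for all values of its parameters.

\medskip
\textbf{Notations and conventions}.
We write $(\na u)_{ij}=\pa_ju_i$, $\dot\varphi=\varphi_t+u\cdot\na\varphi$, and $\|\cdot\|_q=\|\cdot\|_{L^q(\Omega)}$. We set
\[
\theta\triangleq\tr\bA,
\]
so that $|\bA|\le\theta$ in the Frobenius norm. Let $L^p_{\rm sol}$ be the usual space of solenoidal fields, and let $\mathcal P$ be the Helmholtz projection. We fix $p\in(n,6)$ and put
\[
D_p=W^{2,p}\cap W^{1,p}_0\cap L^p_{\rm sol},\qquad X_p=(L^p_{\rm sol},D_p)_{\frac12,2}.
\]
Since $p>2$, we have $D_p\hookrightarrow X_p\hookrightarrow W^{1,p}$. The data always satisfy
\begin{equation}\label{class}
u_0\in X_p,\qquad \bA_0\in W^{1,p},\qquad \bA_0=\bA_0^\top>0\ \text{ on }\overline\Omega,\qquad g\in L^\infty(0,\infty;L^p).
\end{equation}
When $\rho=0$, the datum $u_0$ plays no role and we take it to be zero. We denote by $K$ any number with
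\begin{equation}\label{K}
\|u_0\|_{H^1}+\|\bA_0\|_\infty+\|g\|_{L^\infty(0,\infty;L^2)}\le K.
\end{equation}

\medskip
The local theory is standard. A short proof is given in Section \ref{sec2}.

\begin{Proposition}[\textbf{Local Well-posedness}]\label{local}
Assume \eqref{H} and \eqref{class}. There is $T>0$, depending on the data only through upper bounds for their norms in \eqref{class}, such that \eqref{sys}--\eqref{data} has a unique strong solution with
\begin{equation}\label{reg}
u\in L^2(0,T;D_p),\quad \rho u_t\in L^2(0,T;L^p),\quad \bA\in C([0,T];W^{1,p}),\quad \bA=\bA^\top>0.
\end{equation}
\end{Proposition}

Let $T^*$ be the maximal existence time. Our first theorem is a blow-up criterion that does not involve the stress.

\begin{Theorem}[\textbf{Blow-up Criterion}]\label{th1}
Let $n=2$ or $3$, and assume \eqref{H} and \eqref{class}. If $T^*<\infty$, then $\rho>0$ and
\begin{equation}\label{serrin}
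\|u\|_{L^s(0,T^*;L^r)}=\infty\qquad\text{whenever}\quad \frac2s+\frac nr\le1,\quad n<r\le\infty.
\end{equation}
\end{Theorem}

\begin{Remark}
Condition \eqref{serrin} is Serrin's criterion \cite{S62} for a Newtonian fluid. The criteria of \cite{ChM01,KMT08,FZZ17,WXYY26} assume control of the maximum of the elastic variable. For \eqref{sys} this control is part of the conclusion.
\end{Remark}

Our second theorem is the main result.

\begin{Theorem}[\textbf{Global Well-posedness}]\label{th2}
Assume \eqref{H}, \eqref{class} and \eqref{K}, with $K$ arbitrarily large. There is $\rho_*>0$, depending only on $K,\Omega,p,\mu,\kappa,a$ and $f$, such that $T^*=\infty$ in each of the following cases:
\begin{itemize}
\item[(i)] $n=2$ and $\rho\ge0$ is arbitrary;
\item[(ii)] $n=3$ and $0\le\rho\le\rho_*$.
\end{itemize}
The unique global solution satisfies \eqref{reg} for every $T>0$, and
\begin{equation}\label{unif}
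\operatorname*{ess\,sup}_{t>0}\big(\|u(t)\|_{H^1}+\|\bA(t)\|_q\big)<\infty\qquad\text{for every }q\in[1,\infty).
\end{equation}
For the exponential law \eqref{exp}, there is a constant $C$ such that
\begin{equation}\label{growth}
\|\bA(t)\|_\infty\le Ce^{Ct},\qquad \|\na\bA(t)\|_p\le\exp\exp\big(Ce^{Ct}\big)\qquad\text{for all }t\ge0.
\end{equation}
If $g=0$, then for every $q\in[1,\infty)$ there are $c,C>0$ such that
\begin{equation}\label{decay}
\|u(t)\|_2+\|\bA(t)-\bI\|_q\le Ce^{-ct}.
\end{equation}
\end{Theorem}

\begin{Remark}
Three-dimensional creeping flow is covered with no restriction on the data. In every case, the Weissenberg number and the ratio of polymer viscosity to solvent viscosity may be arbitrarily large, and $\varepsilon$ may be arbitrarily small. The threshold $\rho_*$ does not depend on any derivative of $\bA_0$.
\end{Remark}

\begin{Remark}
On the torus, smooth data give globally smooth solutions. Indeed, the usual product, composition and commutator estimates show that $E_k=1+\rho\|u\|_{H^k}^2+\|\bA\|_{H^k}^2$ satisfies
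\[
E_k'+\mu\|\na u\|_{H^k}^2\le C\big(k,\|\bA\|_\infty\big)\big(1+\|\na u\|_\infty\big)E_k+C\|g\|_{H^k}^2,
\]
and the coefficient of $E_k$ is locally integrable by \eqref{reg}.
\end{Remark}

\begin{Remark}
Condition \eqref{H} allows slightly subexponential rates such as $\exp(\sigma/\log(e+\sigma))$, but it excludes polynomials. We make no claim about the linear PTT, Giesekus, FENE-P or Oldroyd-B models, or about global existence in three dimensions at large Reynolds number.
\end{Remark}

{\it Comments on the proof of Theorem \ref{th1}}.
We write $u=v+w$, where $v$ is the steady Stokes flow driven by the elastic stress. On the torus,
\[
\mu\na w=\mu\na u-\kappa(-\Delta)^{-1}\na\mathcal P\diver\bA,
\]
which is the effective viscous flux $\mathcal G_1$ of \cite{WXYY26}. This splitting was used in \cite{SWZ11,FZZ17,WXYY26}, and the extra regularity of such fluxes goes back to Hoff \cite{H95}. We estimate $v_t$ by duality, which is compatible with the no-slip condition. The relaxation term controls all finite moments of $\bA$. As a result, the flux is bounded in $L^1_tL^\infty_x$ before any pointwise bound on $\bA$ is known.

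It remains to treat $\na v$, a singular integral of $\bA$. Think of $M$ as $\|\bA\|_\infty$ and of $y$ as $\log\|\na\bA\|_p$. An inequality of Beale--Kato--Majda type \cite{BKM84} gives $\|\na v\|_\infty\lesssim My$. Along a trajectory, the trace can grow only while stretching exceeds relaxation; bounds on the stress in terms of the velocity gradient also underlie \cite{R09}. This comparison gives, roughly, $f(M)\lesssim My$. For the law \eqref{exp} we obtain
\[
M\lesssim\log y.
\]
Differentiating the stress equation directly produces the coefficient $\theta f'(\theta)$, which may be of order $M^2y$. The resulting inequality $y'\lesssim y\log^2y$ does not exclude blow-up. However, relaxation moves $\bA$ along straight lines toward $\bI$. We therefore separate the size of $\bA-\bI$ from its shape, much as stretch and orientation are separated in tube models \cite{ML98}. Where the stress is large, relaxation leaves the shape unchanged and damps the gradient of the size. This yields
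\[
y'\lesssim My\lesssim y\log y,
\]
and Osgood's criterion applies.

{\it Comments on the proof of Theorem \ref{th2}}.
In two dimensions the energy already controls a Serrin norm. In three dimensions, the moment bounds are uniform in time and in $\rho\le1$, and every nonlinear term in the equation for $w$ carries a factor $\rho$. A continuity argument then bounds $w$ in $H^1$.

Section \ref{sec2} collects the Stokes estimates and proves Proposition \ref{local}. Theorems \ref{th1} and \ref{th2} are proved in Sections \ref{sec3} and \ref{sec4}.

\section{Preliminaries}\label{sec2}

\subsection{Estimates for the Stokes system}\

Consider
\begin{equation}\label{stokes}
-\mu\Delta z+\na\pi=F,\qquad \diver z=d,\qquad z|_{\pa\Omega}=0,
\end{equation}
where $d$ and $\pi$ have mean zero. The following estimates are due to Cattabriga; see \cite[Section IV.6]{G11} and \cite{AG94}. On the torus they follow from Fourier multiplier theory.

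\begin{Lemma}\label{cat}
Let $1<q<\infty$. If $F\in L^q$ and $d\in W^{1,q}$, then \eqref{stokes} has a unique solution in $W^{2,q}\times W^{1,q}$, and
\begin{equation}\label{cat2}
\|\na z\|_{W^{1,q}}\le C\big(\|F\|_q+\|d\|_{W^{1,q}}\big).
\end{equation}
If $F=\diver\bF$ and $d=0$, then
\begin{equation}\label{cat1}
\|\na z\|_q+\|\pi\|_q\le C\|\bF\|_q.
\end{equation}
\end{Lemma}

In the second case we write $z=\mathcal S\bF$. We also use maximal regularity for the evolution problem \cite{GiS91}.

\begin{Lemma}\label{mr}
Let $\rho>0$, $1<\nu<\infty$, $0<T\le T_0$, and $Z=(L^p_{\rm sol},D_p)_{1-1/\nu,\nu}$. For $z_0\in Z$ and $F\in L^\nu(0,T;L^p)$, the problem $\rho z_t-\mu\mathcal P\Delta z=\mathcal PF$, $z(0)=z_0$, has a unique solution with
\[
\sup_{0\le t\le T}\|z\|_Z+\|z_t\|_{L^\nu(0,T;L^p)}+\|z\|_{L^\nu(0,T;D_p)}\le C\big(\|z_0\|_Z+\|F\|_{L^\nu(0,T;L^p)}\big).
\]
The constant depends only on $\Omega,p,\nu,\rho,\mu$ and $T_0$.
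\end{Lemma}

We need only $\nu=2$, for which $Z=X_p$, and $\nu=\frac43$, for which $X_p\hookrightarrow Z$.

The next inequality is of a familiar type. We prove it because we need it up to the boundary and with linear dependence on $M$.

\begin{Lemma}\label{loglem}
If $\bF\in W^{1,p}$, $M>0$ and $\|\bF\|_\infty\le M$, then
\[
\|\na\mathcal S\bF\|_\infty\le CM\log\Big(e+\frac{\|\na\bF\|_p}{M}\Big).
\]
\end{Lemma}

\begin{proof}
The Gagliardo--Nirenberg inequality gives
\begin{equation}\label{gn}
\|\varphi\|_\infty\le C\big(\delta^{-n/p}\|\varphi\|_p+\delta^{1-n/p}\|\varphi\|_{W^{1,p}}\big),\qquad 0<\delta\le1.
\end{equation}
Fix $x_0\in\Omega$ and a small radius $\delta_0$ depending only on $\Omega$. Put $\delta_j=2^{-j}\delta_0$ and $B_j=B(x_0,\delta_j)$. Choose $\chi_j\in C_c^\infty(B_j)$ with $\chi_j=1$ on $B_{j+1}$ and $|\na^k\chi_j|\le C\delta_j^{-k}$ for $k\le2$. For $J\ge1$, write
\[
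\bF=\sum_{j=0}^J\bF_j+\chi_J\bF,\qquad \bF_0=(1-\chi_0)\bF,\qquad \bF_j=(\chi_{j-1}-\chi_j)\bF\quad(j\ge1).
\]
Let $z_j=\mathcal S\bF_j$, with pressure $\pi_j$. By \eqref{cat1},
\[
\|\na z_j\|_p+\|\pi_j\|_p\le CM\delta_j^{n/p}.
\]
If $B_{j+1}\subset\Omega$, let $c_j$ be the mean of $z_j$ on $B_{j+1}$. Otherwise let $c_j=0$; in that case the extension of $z_j$ by zero vanishes on a fixed fraction of $B_j$. In both cases Poincar\'e's inequality gives
\[
\|z_j-c_j\|_{L^p(B_{j+1}\cap\Omega)}\le CM\delta_j^{1+n/p}.
\]
Set $\zeta=\chi_{j+1}$ and $\tilde z=\zeta(z_j-c_j)$. Since $\bF_j=0$ on $B_{j+1}$, the pair $(\tilde z,\zeta\pi_j)$ solves \eqref{stokes}, up to the normalization of means, with
\[
F=-2\mu\na z_j\na\zeta-\mu(z_j-c_j)\Delta\zeta+\pi_j\na\zeta,\qquad d=(z_j-c_j)\cdot\na\zeta.
\]
Thus \eqref{cat2} gives $\|\na\tilde z\|_{W^{1,p}}\le CM\delta_j^{n/p-1}$. We also have $\|\na\tilde z\|_p\le CM\delta_j^{n/p}$. Hence, by \eqref{gn},
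\[
|\na z_j(x_0)|=|\na\tilde z(x_0)|\le CM.
\]

For the remaining part $z=\mathcal S(\chi_J\bF)$, Lemma \ref{cat} gives
\[
\|\na z\|_p\le CM\delta_J^{n/p},\qquad \|\na z\|_{W^{1,p}}\le C\big(M\delta_J^{n/p-1}+\|\na\bF\|_p\big).
\]
Using \eqref{gn} again and adding the contributions, we find
\[
|\na\mathcal S\bF(x_0)|\le CMJ+C\delta_J^{1-n/p}\|\na\bF\|_p.
\]
Now take the smallest $J\ge1$ with $\delta_J^{1-n/p}\|\na\bF\|_p\le M$.
\end{proof}

\subsection{Differential inequalities and local solutions}\

For a nonnegative function $\varphi$ on $[0,T^*)$, we write
\[
\loc{\varphi}\triangleq\sup_{0\le t<T^*}\int_t^{\min\{t+1,T^*\}}\varphi\,dt'.
\]

\begin{Lemma}\label{ode}
Let $Y,b,d\ge0$, with $Y$ locally absolutely continuous, and let $c>0$.
\begin{itemize}
\item[(i)] If $Y'+cY+d\le b$, then $\sup Y+\loc d\le C(c)\big(Y(0)+\loc b\big)$.
\item[(ii)] If $Y'\le dY+b$, then $\sup Y\le\big(Y(0)+\loc Y+\loc b\big)e^{\loc d}$.
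\end{itemize}
\end{Lemma}

\begin{proof}
For (i), split $\int_0^te^{-c(t-t')}b\,dt'$ into unit intervals to bound $Y$, and then integrate the inequality to bound $\loc d$. For (ii), apply Gronwall's inequality from time $0$ if $t\le1$. If $t>1$, apply it from a time $t'\in[t-1,t]$ with $Y(t')\le\loc Y$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{local}}]
We follow the usual scheme \cite{GS90,FGO98}. Let $R\ge1$ and $T\le R^{-2}$. If $\rho>0$, let $\mathcal B$ be the set of $\tilde u$ with $\tilde u(0)=u_0$ and
\[
\|\tilde u\|_{L^\infty(0,T;X_p)}+\|\tilde u_t\|_{L^2(0,T;L^p)}+\|\tilde u\|_{L^2(0,T;D_p)}\le R.
\]
If $\rho=0$, we require only $\|\tilde u\|_{L^2(0,T;D_p)}\le R$. By weak compactness, $\mathcal B$ is complete for the norm
\[
N(z)=\big(\rho\|z\|^2_{L^\infty(0,T;L^2)}+\|\na z\|^2_{L^2(0,T;L^2)}\big)^{1/2}.
\]

Each $\tilde u\in\mathcal B$ satisfies $\int_0^T\|\tilde u\|_{W^{2,p}}dt\le1$, so it has a bi-Lipschitz flow preserving $\overline\Omega$. Along this flow we solve
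\[
\frac{d}{dt}\bA=\big(\widetilde\bL-\tfrac12f(\theta)\bI\big)\bA+\bA\big(\widetilde\bL-\tfrac12f(\theta)\bI\big)^\top+f(\theta)\bI,
\]
where $\widetilde\bL$ is formed from $\tilde u$. Duhamel's formula shows that $\bA$ stays positive definite. Taking the trace gives
\[
\theta\le\max\{n,\|\tr\bA_0\|_\infty\}\exp\Big(2\int_0^T\|\na\tilde u\|_\infty dt\Big),
\]
so $\bA$ exists on $[0,T]$. Differentiating the transport equation, we get
\[
\frac{d}{dt}\|\na\bA\|_p\le C(1+\|\na\tilde u\|_\infty)\|\na\bA\|_p+C\|\na^2\tilde u\|_p.
\]
Hence $\bA$ is bounded in $C([0,T];W^{1,p})$, independently of $R$.

Let $u$ solve the Stokes problem with right-hand side $\kappa\diver\bA+g-\rho\tilde u\cdot\na\tilde u$ and, if $\rho>0$, with initial value $u_0$. The right-hand side has norm at most $CT^{1/2}R^2$ in $L^2(0,T;L^p)$. By Lemmas \ref{cat} and \ref{mr}, the map $\tilde u\mapsto u$ preserves $\mathcal B$ if $R$ is a large multiple of $1+\|u_0\|_{X_p}$ and $T$ is small.

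Denote differences of two such solutions by $\delta$. Since $H^1\hookrightarrow L^{2p/(p-2)}$, we have $\|\delta\tilde u\cdot\na\bA\|_2\le C\|\na\delta\tilde u\|_2$. The $L^2$ estimates for the two equations therefore give
\[
\sup_{[0,T]}\|\delta\bA\|_2\le C\int_0^T\|\na\delta\tilde u\|_2\,dt,\qquad N(\delta u)^2\le C\int_0^T\big(\|\delta\bA\|_2^2+\rho^2R^2\|\delta\tilde u\|_2^2\big)dt.
\]
The map is thus a contraction for small $T$. The same estimates, on successive short intervals, prove uniqueness in the class \eqref{reg}.
\end{proof}

\section{Blow-up Criterion}\label{sec3}

Let $(u,\bA)$ be the maximal strong solution. From now on, $c_0$ and $C_0$ denote positive constants that depend only on $K,\Omega,p,\mu,\kappa,a,f$, on $\max\{1,\rho\}$, and on an exponent $q$ when one occurs. In particular, they are independent of $t$ and $T^*$, and are uniform for $0\le\rho\le1$.

The trace satisfies
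\begin{equation}\label{trace}
\dot\theta+f(\theta)(\theta-n)=2aD(u):\bA\le2|\na u|\theta.
\end{equation}
We begin with the integral bounds that follow from this equation.

\begin{Lemma}\label{energy}
For every $q\in[1,\infty)$,
\begin{equation}\label{en}
\sup_{0\le t<T^*}\big(\rho\|u\|_2^2+\|\theta\|_q\big)+\loc{\phi}\le C_0,\qquad\text{where}\quad \phi\triangleq\|\na u\|_2^2+\|f(\theta)\|_2^2.
\end{equation}
\end{Lemma}

\begin{proof}
Let $\mathcal E=\frac\rho2\|u\|_2^2+\frac\kappa{2a}\int_\Omega\theta\,dx$. Testing the momentum equation with $u$ and using \eqref{trace}, we obtain
\begin{equation}\label{enid}
\mathcal E'+\mu\|\na u\|_2^2+\frac{\kappa}{2a}\int_\Omega f(\theta)(\theta-n)\,dx=\int_\Omega g\cdot u\,dx.
\end{equation}
Since $f$ is increasing, $f(\theta)(\theta-n)\ge f(n)(\theta-n)$. Poincar\'e's inequality then gives
\[
\mathcal E'+c_0\mathcal E+\frac\mu2\|\na u\|_2^2\le C_0.
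\]
Lemma \ref{ode}(i) bounds $\mathcal E$ and $\loc{\|\na u\|_2^2}$.

Next, multiply \eqref{trace} by $q\theta^{q-1}$ and use $2q|\na u|\theta^q\le|\na u|^2+q^2\theta^{2q}$. This gives
\[
\frac{d}{dt}\|\theta\|_q^q+\|\theta\|_q^q\le\|\na u\|_2^2+\int_\Omega\big(\theta^q+q^2\theta^{2q}-qf(\theta)\theta^{q-1}(\theta-n)\big)dx.
\]
The last integrand is bounded above, because $f$ grows faster than every power. Lemma \ref{ode}(i) now bounds $\|\theta\|_q$.

Finally, let
\[
\Phi(\theta)=\int_{2n}^{\max\{\theta,2n\}}\frac{f(\sigma)}{\sigma}\,d\sigma,
\]
so that $0\le\Phi(\theta)\le\theta f(\theta)\le C_0f(\theta)^2$. By \eqref{trace},
\[
\frac{d}{dt}\int_\Omega\Phi(\theta)\,dx\le\int_{\{\theta>2n\}}\Big(2|\na u|f(\theta)-\frac12f(\theta)^2\Big)dx\le4\|\na u\|_2^2-\frac14\|f(\theta)\|_2^2+C_0.
\]
One more application of Lemma \ref{ode}(i) bounds $\loc{\|f(\theta)\|_2^2}$.
\end{proof}

We split the velocity by setting
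\[
v\triangleq\kappa\mathcal S\bA,\qquad w\triangleq u-v.
\]
The effective viscous flux is $\mu\na w$. The elastic force drops out of the equation for $w$, which reads
\begin{equation}\label{weq}
\rho w_t-\mu\mathcal P\Delta w=\mathcal P\big(g-\rho v_t-\rho u\cdot\na u\big),\qquad \diver w=0,\qquad w|_{\pa\Omega}=0.
\end{equation}
The next lemma bounds $v_t$ without using any derivative of $\bA$.

\begin{Lemma}\label{vlem}
For every $q\in(1,\infty)$ and almost every $t\in(0,T^*)$,
\begin{equation}\label{vest}
\|v\|_\infty+\|\na v\|_q\le C_0,\qquad \|v_t\|_p^2\le C_0\phi.
\end{equation}
\end{Lemma}

\begin{proof}
The first bound follows from \eqref{cat1}, \eqref{en} and Sobolev's inequality.

For the second, let $F\in L^{p'}$, with mean zero if $\Omega=\mathbb T^n$, and let $z$ solve \eqref{stokes} with $d=0$. Since $p'>\frac65$, there is $b>2$ such that
\[
\|\na^2z\|_{p'}+\|\na z\|_b\le C_0\|F\|_{p'}.
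\]
Testing the equations for $z$ and $v$ against each other gives
\[
\int_\Omega v\cdot F\,dx=-\kappa\int_\Omega\bA:\na z\,dx.
\]
We differentiate in time and integrate the transport term by parts. There is no boundary term, because $u$ vanishes on $\pa\Omega$. Thus
\[
\int_\Omega v_t\cdot F\,dx=-\kappa\int_\Omega\bA:(u\cdot\na)\na z\,dx-\kappa\int_\Omega\big(\bL\bA+\bA\bL^\top-f(\theta)(\bA-\bI)\big):\na z\,dx.
\]
By H\"older's inequality and duality,
\[
\|v_t\|_p\le C_0\|u\|_6\|\theta\|_{\frac{6p}{6-p}}+C_0\big(\|\na u\|_2+\|f(\theta)\|_2\big)\|1+\theta\|_{\frac{2b}{b-2}}.
\]
The claim follows from \eqref{en} and $\|u\|_6\le C_0\|\na u\|_2$.
\end{proof}

Let $Y\triangleq\|\na w\|_2^2$. If $\rho>0$, we test \eqref{weq} with $-\mathcal P\Delta w$ and use \eqref{cat2}, \eqref{en} and \eqref{vest}. We obtain
\begin{equation}\label{H1}
\rho Y'+c_0\|w\|_{H^2}^2\le C_0\big(1+\rho^2\phi+\rho^2\|u\cdot\na u\|_2^2\big),\qquad Y(0)+\loc Y\le C_0.
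\end{equation}

In the rest of this section we assume that
\begin{equation}\label{U}
\rho=0,\qquad\text{or}\qquad \mathcal U\triangleq\loc{\|u\|_r^s}<\infty\ \text{ for some }r\in(n,\infty]\text{ with }\frac2s+\frac nr=1.
\end{equation}
The constants $C,C_1,C_2,\dots$ may now depend also on $\rho$, $r$, $\mathcal U$ and the norms in \eqref{class}. They do not depend on $t$ or $T^*$.

\begin{Lemma}\label{flux}
Assume \eqref{U}, and let $h(t)\triangleq\|w(t)\|_{W^{2,p}}$. Then
\begin{equation}\label{hest}
\operatorname*{ess\,sup}_{0<t<T^*}\|u\|_{H^1}+\loc h\le C.
\end{equation}
\end{Lemma}

\begin{proof}
If $\rho=0$, then \eqref{weq} and \eqref{cat2} give $h\le C\|g\|_p$, and \eqref{hest} follows from \eqref{vest}.

Let $\rho>0$. By \eqref{vest} and the Gagliardo--Nirenberg and Young inequalities, for every $\delta>0$,
\begin{align*}
\|u\cdot\na u\|_2^2&\le\|u\|_r^2\|\na u\|_{\frac{2r}{r-2}}^2\le C\|u\|_r^2\Big(1+Y^{1-\frac nr}\|w\|_{H^2}^{\frac{2n}r}\Big)\\
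&\le\delta\|w\|_{H^2}^2+C_\delta\big(1+\|u\|_r^s\big)(1+Y).
\end{align*}
We insert this in \eqref{H1} with $\delta$ small. Lemma \ref{ode}(ii), followed by integration over unit intervals, gives
\begin{equation}\label{H2}
\sup_{0\le t<T^*}Y+\loc{\|w\|_{H^2}^2}\le C.
\end{equation}
In particular, $u$ is bounded in $H^1$. Agmon's inequality, the embedding $H^1\hookrightarrow L^p$ and \eqref{vest} now yield
\begin{equation}\label{uinf}
\|u\|_\infty\le C\big(1+\|w\|_{H^2}\big)^{1/2},\qquad \|u\cdot\na u\|_p\le C\big(1+\|w\|_{H^2}\big)^{3/2}.
\end{equation}
Together with \eqref{en} and \eqref{vest}, this shows that
\[
\loc{\|g-\rho v_t-\rho u\cdot\na u\|_p^{4/3}}\le C.
\]

We apply Lemma \ref{mr} with $\nu=\frac43$. Since $v(0)\in D_p$, we have $w(0)\in X_p$, and the lemma bounds the integral of $h$ over $[0,2]\cap[0,T^*)$. For $t\ge1$, apply it to $\eta w$, where $\eta$ is a Lipschitz function of time that rises linearly from $0$ to $1$ on $[t-1,t]$ and equals $1$ afterwards. The additional source $\rho\eta'w$ is bounded in $L^p$ by \eqref{H2}. This bounds the integral of $h$ over $[t,t+1]\cap[0,T^*)$, uniformly in $t$.
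\end{proof}

We now introduce the size and shape of the stress. Fix a smooth nondecreasing function $\omega:[0,\infty)\to[1,\infty)$ with $\omega(\sigma)=\sigma-n$ for $\sigma\ge2n$. Define
\[
\ell\triangleq\log\omega(\theta),\qquad \bS\triangleq\frac{\bA-\bI}{\omega(\theta)},\qquad U\triangleq(\ell,\bS).
\]
The weight $\omega(\theta)$ is comparable to $1+\theta$, so $|\bS|\le C$. From the definitions and the identity $\bA=\bI+e^\ell\bS$, we get
\begin{equation}\label{equiv}
C^{-1}|\na U|\le\frac{|\na\bA|}{1+\theta}\le C|\na U|.
\end{equation}
Set
\[
M(t)\triangleq1+\|\theta(t)\|_\infty,\qquad y(t)\triangleq\log\big(e+\|\na U(t)\|_p\big).
\]
We apply Lemmas \ref{cat} and \ref{loglem} to $v$, and Sobolev's inequality to $w$. In view of \eqref{equiv}, this gives
\begin{equation}\label{lip}
\|\na u\|_\infty\le C_1(My+h),\qquad \|\na^2u\|_p\le C\big(M\|\na U\|_p+h\big).
\end{equation}

The point of the next estimate is that neither $f(\theta)$ nor $f'(\theta)$ appears on its right-hand side.

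\begin{Lemma}\label{grad}
For almost every $t\in(0,T^*)$,
\begin{equation}\label{yineq}
y'\le C(My+h).
\end{equation}
\end{Lemma}

\begin{proof}
Let $\bQ=\bL\bA+\bA\bL^\top$ and
\[
\beta(\sigma)=f(\sigma)\Big(1-\frac{(\sigma-n)\omega'(\sigma)}{\omega(\sigma)}\Big).
\]
The function $\beta$ is smooth and vanishes for $\sigma\ge2n$. Below, $\omega,\omega',f$ and $\beta$ are evaluated at $\theta$. From \eqref{trace},
\begin{equation}\label{leq}
\dot\ell=\frac{\omega'}{\omega}\tr\bQ+\beta-f.
\end{equation}
Since $\dot\bS=\bQ/\omega-f\bS-\dot\ell\,\bS$, the terms $f\bS$ cancel, and
\begin{equation}\label{Seq}
\dot\bS=\frac{\bQ}{\omega}-\frac{\omega'}{\omega}(\tr\bQ)\bS-\beta\bS.
\end{equation}

The quantities $\bA/\omega$, $\omega'$, $\bS$ and $\beta$ are bounded. Their spatial gradients are bounded by $C|\na U|$. This follows from \eqref{equiv}, because $\omega''$ and $\beta'$ vanish for $\sigma\ge2n$. Differentiating \eqref{leq} and \eqref{Seq} in $x_k$ therefore gives
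\[
(\pa_t+u\cdot\na)\pa_kU=-\big(f'(\theta)\pa_k\theta,\,0\big)+R_k,\qquad |R_k|\le C(1+|\na u|)|\na U|+C|\na^2u|,
\]
where $R_k$ includes the commutator $-\pa_ku\cdot\na U$.

On compact subintervals of $[0,T^*)$, the velocity lies in $L^1_tW^{1,\infty}_x$ and the right-hand side lies in $L^1_tL^p_x$. We may thus multiply by $|\na U|^{p-2}\pa_kU$, sum over $k$ and integrate. The relaxation term has a good sign, since
\[
f'(\theta)\na\theta\cdot\na\ell=\frac{f'(\theta)\omega'(\theta)}{\omega(\theta)}|\na\theta|^2\ge0.
\]
Discarding it, we obtain
\[
\frac{d}{dt}\|\na U\|_p\le C\big(1+\|\na u\|_\infty\big)\|\na U\|_p+C\|\na^2u\|_p.
\]
Divide by $e+\|\na U\|_p$ and use \eqref{lip}. As $M,y\ge1$, this proves \eqref{yineq}.
\end{proof}

Let $m$ be the inverse function of $f$ on $[f(0),\infty)$, extended by zero to $[0,f(0)]$. It is continuous and nondecreasing. Since $f(\sigma)\ge c_0\sigma^2$, we have
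\begin{equation}\label{mroot}
m(\xi)\le C\xi^{1/2}\qquad\text{for }\xi\ge0.
\end{equation}
We write $\overline M(t)=\max_{[0,t]}M$ and $\overline y(t)=\max_{[0,t]}y$. The following lemma compares stretching with relaxation.

\begin{Lemma}\label{max}
Assume \eqref{U}. For every $t\in[0,T^*)$,
\begin{equation}\label{Mest}
\overline M(t)\le C\Big(1+m\big(C_2\,\overline y(t)^2\big)\Big).
\end{equation}
\end{Lemma}

\begin{proof}
Fix $t$, and abbreviate $\overline M=\overline M(t)$ and $\overline y=\overline y(t)$. By Lemma \ref{flux}, there is $C_3$ such that
\[
2C_1\int_{t_1}^{t_2}h\,dt'\le C_3(1+t_2-t_1)\qquad\text{for }0\le t_1\le t_2<T^*.
\]
Put $C_4=4C_1+2C_3$ and
\[
\Theta=\max\big\{2n,\ \|\tr\bA_0\|_\infty,\ m(C_4\overline M\overline y)\big\}.
\]
Follow any particle trajectory, and suppose that $\theta(t_2)>\Theta$ at some time $t_2\le t$. Let $t_1<t_2$ be the last earlier time at which $\theta=\Theta$. On $[t_1,t_2]$ we have $\theta\ge2n$ and $f(\theta)\ge C_4\overline M\overline y$. Hence \eqref{trace} and \eqref{lip} give
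\[
\frac{d}{dt'}\log\theta\le2\|\na u\|_\infty-\frac12f(\theta)\le2C_1h-C_3\overline M\overline y\le2C_1h-C_3.
\]
Integrating, we find $\theta(t_2)\le e^{C_3}\Theta$. Since the trajectories fill $\overline\Omega$,
\begin{equation}\label{implicit}
\overline M\le C\big(1+m(C_4\overline M\overline y)\big).
\end{equation}
By \eqref{mroot}, this implies $\overline M\le C\overline y$. Substituting this bound into the right-hand side of \eqref{implicit} gives \eqref{Mest}.
\end{proof}

We can now close the estimates.

\begin{Lemma}\label{close}
If \eqref{U} holds, then $T^*=\infty$. If in addition $f$ is given by \eqref{exp}, then \eqref{growth} holds.
\end{Lemma}

\begin{proof}
Let $\Gamma(\xi)=\xi\big(1+m(C_2\xi^2)\big)$ for $\xi\ge1$. We integrate \eqref{yineq} and use \eqref{hest} and \eqref{Mest}. Since $\Gamma\ge1$, we obtain
\[
\overline y(t)\le R(t)\triangleq C+C\int_0^t\Gamma(\overline y)\,dt'.
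\]
As $\Gamma$ is increasing, $R'\le C\Gamma(R)$, and therefore
\begin{equation}\label{osg}
\int_{R(0)}^{R(t)}\frac{d\xi}{\Gamma(\xi)}\le Ct.
\end{equation}
On the other hand, write $(1+m)^{-1}=\int_m^\infty(1+\sigma)^{-2}d\sigma$ and substitute $e^\zeta=C_2\xi^2$. Fubini's theorem and \eqref{H} give
\[
\int_1^\infty\frac{d\xi}{\Gamma(\xi)}=\frac12\int_{\log C_2}^\infty\frac{d\zeta}{1+m(e^\zeta)}=\frac12\int_0^\infty\frac{(\log f(\sigma)-\log C_2)_+}{(1+\sigma)^2}\,d\sigma=\infty.
\]

Suppose that $T^*<\infty$. Then \eqref{osg} bounds $y$ on $[0,T^*)$. By \eqref{Mest} and \eqref{equiv}, $\bA$ is bounded in $W^{1,p}$ on this interval. If $\rho>0$, Lemma \ref{mr} with $\nu=2$, applied to the momentum equation, gives
\[
\|u(t)\|_{X_p}^2\le C(T^*)\Big(1+\int_0^t\|u\|_\infty^2\|u\|_{X_p}^2\,dt'\Big).
\]
By \eqref{H2} and \eqref{uinf}, $\|u\|_\infty^2$ is integrable on $(0,T^*)$. Gronwall's inequality thus bounds $u$ in $X_p$. For every $\rho\ge0$, Proposition \ref{local}, applied at a time close to $T^*$, now extends the solution past $T^*$. This contradiction proves that $T^*=\infty$.

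For the law \eqref{exp}, we have $m(\xi)\le C\log(e+\xi)$. Then \eqref{osg} gives $\overline y(t)\le\exp(Ce^{Ct})$, and \eqref{Mest} gives $M(t)\le Ce^{Ct}$. Since $\|\na\bA\|_p\le CMe^y$, we obtain \eqref{growth}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th1}}]
Let $T^*<\infty$. Suppose that $\rho=0$, or that one of the norms in \eqref{serrin} is finite. In the latter case, H\"older's inequality in time allows us to lower $s$ until $\frac2s+\frac nr=1$. In either case \eqref{U} holds, which contradicts Lemma \ref{close}.
\end{proof}

\section{Global Well-posedness}\label{sec4}

Lemmas \ref{energy} and \ref{vlem} and the inequality \eqref{H1} were obtained without the assumption \eqref{U}. We now use them to verify it.

\begin{Lemma}\label{verify}
There is $\rho_*\in(0,1]$, depending only on $K,\Omega,p,\mu,\kappa,a$ and $f$, such that \eqref{U} holds in both cases of Theorem \ref{th2}.
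\end{Lemma}

\begin{proof}
We may assume $\rho>0$. If $n=2$, Ladyzhenskaya's inequality and \eqref{en} give
\[
\loc{\|u\|_4^4}\le C_0\sup_{t<T^*}\|u\|_2^2\ \loc{\|\na u\|_2^2}\le C_0\rho^{-1}.
\]
Thus \eqref{U} holds with $r=s=4$.

Let $n=3$ and $\rho\le1$. By \eqref{vest} and interpolation,
\[
\|u\cdot\na u\|_2^2\le\|u\|_6^2\|\na u\|_3^2\le C_0(1+Y)\big(1+Y^{1/2}\|w\|_{H^2}\big).
\]
We insert this in \eqref{H1} and absorb the $H^2$ norm by Young's inequality. This yields
\[
\rho Y'+c_0Y\le C_0+C_0\rho^2\phi+K_1\rho^2(1+Y)^3,
\]
where $K_1$ has the same dependence as $C_0$. On any interval $[0,t]$ on which $K_1\rho^2(1+Y)^3\le1$, it follows that
\[
Y(t)\le Y(0)+\frac{C_0+1}{c_0}+C_0\rho\int_0^te^{-c_0(t-t')/\rho}\phi(t')\,dt'\le K_2.
\]
In the last step we used $\rho\le1$ and $Y(0)+\loc\phi\le C_0$. The constant $K_2\ge Y(0)$ is independent of $t$ and $\rho$.

Choose $\rho_*\le1$ so that $K_1\rho_*^2(2+K_2)^3\le1$, and let $\rho\le\rho_*$. If $Y\le K_2+1$ on $[0,t]$, then the estimate above gives $Y\le K_2$ there. Since $Y$ is continuous, $Y\le K_2$ on all of $[0,T^*)$. By \eqref{vest}, $u$ is bounded in $L^6$, so \eqref{U} holds with $r=6$ and $s=4$.
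\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th2}}]
Lemmas \ref{verify} and \ref{close} give $T^*=\infty$ and \eqref{growth}. Uniqueness is contained in Proposition \ref{local}, and \eqref{unif} follows from \eqref{en} and \eqref{hest}.

It remains to prove \eqref{decay}. Let $g=0$, and consider the usual free energy
\[
\mathcal F=\frac\rho2\|u\|_2^2+\frac\kappa{2a}\int_\Omega\big(\tr\bA-\log\det\bA-n\big)dx.
\]
Since $\tr\bL=0$, we have
\[
(\pa_t+u\cdot\na)\log\det\bA=f(\theta)\big(\tr\bA^{-1}-n\big).
\]
Combining this with \eqref{enid} gives
\[
\mathcal F'+\mu\|\na u\|_2^2+\frac\kappa{2a}\int_\Omega f(\theta)\tr\big(\bA+\bA^{-1}-2\bI\big)dx=0.
\]
Each eigenvalue $\xi>0$ of $\bA$ satisfies
\[
\xi+\xi^{-1}-2\ \ge\ \xi-1-\log\xi\ \ge\ (\sqrt\xi-1)^2.
\]
The first inequality, the bound $f\ge f(0)$ and Poincar\'e's inequality give $\mathcal F'+c\mathcal F\le0$. The second inequality, the Cauchy--Schwarz inequality and \eqref{en} give $\|\bA-\bI\|_1\le C\mathcal F^{1/2}$. Interpolating with the uniform bound in $L^{2q}$, we see that $\|\bA-\bI\|_q$ decays exponentially.

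If $\rho>0$, the decay of $\|u\|_2$ is contained in that of $\mathcal F$. If $\rho=0$, then $u=\kappa\mathcal S(\bA-\bI)$, and it follows from \eqref{cat1}. This proves Theorem \ref{th2}.
\end{proof}

\end{document}
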